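\documentclass{amsart}

\usepackage{amssymb}
\usepackage{microtype}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black,bookmarks=false]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Oo}{\mathcal{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Finiteness of universally optimal spherical codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for each $n \geq 3$ there are only finitely many universally optimal configurations on the sphere $S^{n-1}$, and that none has more than $5^{n^4}$ points. For this, we study the $p$-adic absolute values of the inner products in a balanced configuration, that is, one which is in equilibrium under every pair potential. We also show that a balanced configuration with minimal angle $\theta$ has $O_n(\theta^{-(n-1)+1/(n-1)})$ points, so that large optimal spherical codes are never balanced.
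\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A finite subset $C$ of the unit sphere $S^{n-1} \subseteq \R^n$ is universally optimal if it minimizes the energy
\[
\sum_{\substack{x,y \in C \\ x \neq y}} f(\langle x, y\rangle)
\]
among all subsets of the same size, for every smooth function $f$ on $[-1,1)$ whose derivatives are all nonnegative. Such a configuration is a ground state for all inverse power laws and all Gaussians at once, and it is an optimal spherical code. The notion is due to Cohn and Kumar \cite{CK}. Their examples include the regular simplices and cross polytopes, the icosahedron, the $600$-cell, and the shortest vectors of the $E_8$ and Leech lattices.

On the circle every regular polygon is universally optimal. In higher dimensions, the numerical search in \cite{Ballinger} suggests that universal optima are rare. For instance, the only ones known in $S^3$ are the regular simplices, the cross polytope, and the $600$-cell. To our knowledge, however, there was no $n \geq 4$ for which the number of universal optima in $S^{n-1}$ was known to be finite.

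In this paper, we prove finiteness in every dimension. More precisely, we show in Theorem~\ref{thm:universal} that for $n \geq 3$ a universal optimum in $S^{n-1}$ satisfies
\[
|C| \leq 5^{n^4},
\]
and that there are finitely many of them up to isometry. Much less than universal optimality is needed for this. It suffices that $C$ minimizes the energy for $f(u) = (1+u)^k$ for infinitely many $k$, or for an unbounded set of inverse power laws. We obtain the same conclusion in real projective space.

Nonexistence of universal optima has so far been known in a few situations. In 1957, Leech \cite{Leech} classified the configurations in $S^2$ that are in equilibrium under every force law, and this determines the universal optima for $n=3$. Cohn and Kumar \cite{CK} excluded the sizes strictly between $n+1$ and $2n$. In $S^3$, Cohn, Conway, Elkies, and Kumar \cite{CCEK} found that the $D_4$ root system is not universally optimal, and they conjectured that no configuration of $24$ points is. De Laat, Leijenhorst, and De Muinck Keizer \cite{LLM} settled this by proving that $D_4$ is the unique optimal code of its size, through an exact solution of the second level of the Lasserre hierarchy. Cheng and Yu \cite{CY} recently gave another proof by classifying the $5$-designs with $24$ points.

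These arguments do not extend to all large sizes. One cannot expect to identify the optimal code for each size, and one cannot assume that a universal optimum attains the linear programming bound, since \cite{CLL} gives one in $S^{15}$ whose proof requires three-point bounds. Nor is it enough to pass to the flat limit. The $E_8$ and Leech lattices are universally optimal in Euclidean space \cite{CKMRV}, and the same has been announced for the triangular lattice \cite{OpenAI}.

We return to the property studied by Leech. A configuration $C$ is balanced if, for each $x \in C$ and each distance, the points of $C$ at that distance from $x$ sum to a multiple of $x$. Universal optima are balanced, and so are the spherical embeddings of association schemes. When the balance is forced by a group, Jordan's theorem on finite linear groups leads one to expect that $C$ is sparse. But Cohn, Elkies, Kumar, and Sch\"urmann \cite{CEKS} showed that balance need not come from symmetry. We prove sparsity without any group: by Theorem~\ref{thm:sparse}, a balanced configuration with minimal angle $\theta$ has
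\[
O_n\bigl(\theta^{-(n-1)+1/(n-1)}\bigr)
\]
points, whereas the largest codes with this angle have on the order of $\theta^{-(n-1)}$ points. It follows that in each dimension $n\geq 3$ only finitely many optimal spherical codes are balanced.

The obstruction we find is arithmetic. A balanced configuration that fills the sphere evenly is a spherical design of high strength. For $n \geq 3$, every prime $p > n$ occurs in the denominator of a moment of the sphere of degree $2p-2$. So unless $p$ divides $|C|$, some inner products should have $p$ in their denominators. On the other hand, balance forces the inner products between nearby points to be $p$-adic integers once $p$ exceeds a constant. Our main technical contribution, Proposition~\ref{prop:local}, connects these two facts. It produces points $y$ for which the $p$-adically largest inner product $\langle x,y\rangle$ is attained by a point $x$ close to $y$. The outcome is Theorem~\ref{thm:primes}, which says that $|C|$ is divisible by every prime in a long interval. This is impossible for a well-separated configuration.

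Arithmetic has been used against highly structured designs before, notably by Bannai and Damerell \cite{BD} for tight designs, and $p$-adic arguments appear in Kuperberg's work on equal-weight quadrature \cite{Kuperberg}. Our Lemma~\ref{lem:integral} is a version of the familiar fact that the eigenvalues of an association scheme are algebraic integers. The device of extending a $p$-adic absolute value to real coordinates is known from Monsky's theorem on dissections of a square \cite{Monsky}.

The proofs use no computer calculations. The bound $5^{n^4}$ is surely far too large, and it does not bring a classification in $S^3$ within reach.

The paper is organized as follows. In Section~\ref{sec:designs}, we relate balanced configurations to spherical designs. In Section~\ref{sec:padic}, we prove the divisibility theorem, and in Section~\ref{sec:bounds} we turn it into bounds on the size. Section~\ref{sec:applications} contains the applications to universal optima, optimal codes, and Riesz energy.

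\section{Balanced configurations and designs}\label{sec:designs}

\subsection{Shells}

Throughout, $n \geq 3$ and $C \subseteq S^{n-1}$ is a set of $N \geq 2$ points. We write $d(x,y)$ for the angle between $x$ and $y$, and $B(o,\rho)$ for the closed cap with center $o$ and angular radius $\rho$. The minimal angle and the covering radius of $C$ are
\[
\theta = \min_{\substack{x,y \in C\\ x \neq y}} d(x,y) \qquad\text{and}\qquad \eta = \max_{z \in S^{n-1}} \min_{x \in C} d(z,x).
\]
The notation $a \ll b$ means that $a \leq cb$ for a constant $c$ depending only on $n$.

For $\lambda \geq 1$, a cap of radius $\lambda\rho$ has at most $\lambda^{n-1}$ times the area of a cap of radius $\rho$. The caps of radius $\theta/2$ around the points of $C$ have disjoint interiors, so
\begin{equation}\label{eq:volume}
N \leq (2\pi/\theta)^{n-1} \qquad\text{and}\qquad |C \cap B(o,\rho)| \leq (1+2\rho/\theta)^{n-1}.
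\end{equation}

For $x \in C$ and $u \in [-1,1]$, we call
\[
S(x,u) = \{y \in C \mid \langle x,y\rangle = u\}
\]
the shell around $x$ of radius $\arccos u$. The set $C$ is balanced if the sum of each shell around $x$ is a multiple of $x$, for all $x \in C$. Taking the inner product with $x$ identifies the multiple, so the condition reads
\begin{equation}\label{eq:balanced}
\sum_{y \in S(x,u)} y = |S(x,u)|\, u\, x.
\end{equation}

\begin{lemma}\label{lem:finite}
For fixed $n$ and $N$, there are finitely many balanced configurations up to isometry.
\end{lemma}

\begin{proof}
Let $u<1$ be an inner product occurring in $C$. Join two points if their inner product is $u$, and delete the isolated vertices. By \eqref{eq:balanced}, $u$ is an eigenvalue of the transition matrix of the simple random walk on this graph. There are finitely many graphs on at most $N$ vertices, so there are finitely many possible Gram matrices.
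\end{proof}

\subsection{Designs}

Let $\sigma$ be the uniform probability measure on $S^{n-1}$. The set $C$ is a spherical $t$-design \cite{DGS} if $\sum_{x \in C} g(x) = N \int g \, d\sigma$ for all polynomials $g$ of degree at most $t$.

\begin{lemma}\label{lem:vanishing}
If $C$ is balanced and is not a $t$-design, then some nonzero homogeneous polynomial of degree at most $t$ vanishes on $C$.
\end{lemma}

\begin{proof}
For $1 \leq j \leq t$, let $F_j(z) = \sum_{y \in C} \langle z,y\rangle^j$. Grouping the terms by shells shows that $\nabla F_j(x)$ is a multiple of $x$ for each $x \in C$. Hence the homogeneous polynomials
\[
z_a\, \partial_b F_j(z) - z_b\, \partial_a F_j(z), \qquad 1 \leq a < b \leq n,
\]
vanish on $C$. If they are all zero, then each $F_j$ is constant on the sphere and therefore equal to its average:
\[
\sum_{y \in C} \langle z,y\rangle^j = N \int \langle z,y\rangle^j \, d\sigma(y) \qquad \text{for all } z \in S^{n-1}.
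\]
The $j$th powers of linear forms span the homogeneous polynomials of degree $j$, so $C$ would be a $t$-design.
\end{proof}

\begin{lemma}\label{lem:design}
If $C$ is balanced and $t\eta < 1$, then $C$ is a $t$-design.
\end{lemma}

\begin{proof}
Otherwise, let $g$ be the polynomial from Lemma~\ref{lem:vanishing}, and let $|g|$ attain its maximum $\|g\| > 0$ on the sphere at $z$. Choose $x \in C$ with $d(x,z) \leq \eta$. On a great circle through $x$ and $z$, the function $g$ is a trigonometric polynomial of degree at most $t$. Bernstein's inequality gives $\|g\| = |g(z)-g(x)| \leq t\eta\|g\|$, a contradiction.
\end{proof}

The next lemma shows that a balanced configuration with a reasonable packing density has no large holes. It is used only for Theorem~\ref{thm:sparse}, and not for the finiteness of universal optima. We need the following theorem of Wongkew \cite{Wongkew}: if $Z$ is the zero set of a nonzero polynomial of degree at most $k$ on $\R^n$, then the set of points within distance $\rho \leq 2$ of the part of $Z$ in the unit ball has volume $\ll k\rho$.

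\begin{lemma}\label{lem:holes}
If $C$ is balanced and $\delta = N\theta^{n-1}$, then $\eta \ll \theta/\delta$.
\end{lemma}

\begin{proof}
We first recall why a $t$-design has $\eta \ll 1/(t+1)$; see \cite{FL}. We may assume $t \geq 1$. Let $G$ be the Gegenbauer polynomial for $S^{n-1}$ of degree $\ell = \lfloor (t+1)/2 \rfloor$, let $\xi$ be its largest zero, and put $P(u) = G(u)/(u-\xi)$. For $\xi' < \xi$, the polynomial
\[
(u-\xi')P(u)^2 = G(u)P(u) + (\xi-\xi')P(u)^2
\]
has degree at most $t$. With $u = \langle z,x\rangle$ and $z$ fixed, its integral over $x$ is positive by orthogonality. So some $x \in C$ has $\langle z,x\rangle > \xi'$. This gives $\eta \leq \arccos\xi$, and $\arccos \xi \ll 1/\ell$ by \cite[Theorem~8.1.1]{Szego}.

In particular, there is a largest $t \geq 0$ for which $C$ is a $t$-design. By Lemma~\ref{lem:vanishing}, the lines through the points of $C$ lie in the zero set $Z$ of a nonzero polynomial of degree at most $t+1$. Consider the $N$ sectors of the unit ball spanned by the caps of radius $\theta/2$ around the points of $C$. They have disjoint interiors, their total volume is at least a constant times $\delta$, and they lie within distance $\theta/2$ of the part of $Z$ in the unit ball. By Wongkew's theorem, $\delta \ll (t+1)\theta$. Hence $\eta \ll 1/(t+1) \ll \theta/\delta$.
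\end{proof}

\section{Inner products and $p$-adic absolute values}\label{sec:padic}

In this section, $C$ is balanced and $p$ is a prime. Let $K \subseteq \R$ be the field generated by the coordinates of the points of $C$. We fix an extension $|\cdot|_p$ of the $p$-adic absolute value from $\Q$ to $K$. One exists because $K$ is finitely generated: use the Gauss norm for a transcendence basis, and then extend to a finite extension \cite[Chapter~XII]{Lang}. It satisfies
\[
|a+b|_p \leq \max\{|a|_p, |b|_p\}.
\]
We write $\Oo = \{a \in K \mid |a|_p \leq 1\}$ for the valuation ring and $\mathbb{F}$ for its residue field. Distances and caps always refer to the usual geometry of the sphere.

\subsection{Integrality at short range}

\begin{lemma}\label{lem:integral}
Let $u$ be an inner product between points of $C$. If $|S(x,u)| < p$ for all $x \in C$, then $u \in \Oo$.
\end{lemma}

\begin{proof}
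Put $\|x\|_p = \max_i |x_i|_p$, which is positive for $x \in C$. Among the points $x$ for which $S(x,u)$ is nonempty, choose one with $\|x\|_p$ maximal. Each $y \in S(x,u)$ has $x \in S(y,u)$, and so $\|y\|_p \leq \|x\|_p$. The integer $|S(x,u)|$ is not divisible by $p$. Hence \eqref{eq:balanced} gives $|u|_p \|x\|_p \leq \|x\|_p$.
\end{proof}

\subsection{Localizing the maximum}

Distant shells may be large, so Lemma~\ref{lem:integral} says nothing about them. To reach them, we use that for fixed $y$ the points $x$ at which $|\langle x,y\rangle|_p$ is maximal form a union of shells around $y$. The following lemma limits where such a union can lie.

\begin{lemma}\label{lem:onesided}
Let $T \subseteq C$ be nonempty and disjoint from the cap $B = B(o,\rho)$. Then there are a point $z \in T$ and a cap $B' \subseteq B$ of radius $\rho/5$ such that, for every $y \in C \cap B'$, the shell around $y$ through $z$ is not contained in $T$.
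\end{lemma}

\begin{proof}
Let $z$ be a point of $T$ closest to $o$, and put $a = d(o,z)$, so that $\rho < a \leq \pi$. Let $o'$ be the point at distance $\rho/2$ from $o$ on a shortest arc from $o$ to $z$, and let $B' = B(o',\rho/5)$. For $y \in C \cap B'$, the angles $\alpha = d(y,z)$ and $\beta = d(y,o)$ satisfy
\[
\alpha \leq a - \tfrac{3}{10}\rho \qquad\text{and}\qquad \beta \leq \tfrac{7}{10}\rho.
\]
Therefore $\alpha^2+\beta^2 \leq a^2 - \frac{60}{100}a\rho + \frac{58}{100}\rho^2 < a^2$.

We claim that
\begin{equation}\label{eq:obtuse}
\cos\alpha\cos\beta > \cos a.
\end{equation}
If $\gamma = \max\{\alpha,\beta\}$ is at least $\pi/2$, then $\cos\alpha\cos\beta \geq \cos\gamma > \cos a$. Otherwise $\alpha+\beta<\pi$. The function $v \mapsto \cos\sqrt{v}$ is convex on $[0,\pi^2]$, so
\[
\cos\alpha\cos\beta = \frac{\cos(\alpha+\beta)+\cos(\alpha-\beta)}{2} \geq \cos\sqrt{\alpha^2+\beta^2} > \cos a.
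\]

By \eqref{eq:balanced}, the average of $\langle x,o\rangle$ over the shell $S(y,\cos\alpha)$ is $\cos\alpha\cos\beta$. By \eqref{eq:obtuse}, this shell contains a point $x$ with $d(o,x) < a$, and such a point is not in $T$.
\end{proof}

The set on which the maximum is attained varies with $y$. We control this variation by reducing a matrix of bounded rank to the residue field.

\begin{proposition}\label{prop:local}
Let $q$ be a polynomial with rational coefficients such that the matrix $(q(\langle x,y\rangle))_{x,y \in C}$ has rank at most $D$ and no zero column. For $y \in C$, put
\[
\nu(y) = \max_{x \in C} |q(\langle x,y\rangle)|_p.
\]
Let $B$ be a cap of radius $5^D r$, and let $Y \subseteq C$ meet every cap of radius $r$ contained in $B$. Then there are $x \in C \cap B$ and $y \in Y \cap B$ with $|q(\langle x,y\rangle)|_p = \nu(y)$.
\end{proposition}

\begin{proof}
Divide each column of the matrix by one of its entries of largest absolute value. The resulting matrix has entries in $\Oo$, and all its minors of order $D+1$ vanish. Its reduction to $\mathbb{F}$ therefore has rank at most $D$. Let $w_y \in \mathbb{F}^C$ be the reduced column indexed by $y$. This is a nonzero vector, and its support is
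\[
T_y = \{x \in C \mid |q(\langle x,y\rangle)|_p = \nu(y)\}.
\]
Whether $x$ lies in $T_y$ depends only on $\langle x,y\rangle$, so $T_y$ is a union of shells around $y$.

For a cap $A$, let $W(A)$ be the span of the vectors $w_y$ with $y \in Y \cap A$. Start with $B_0 = B$. If $B_i$ contains a cap $A$ of one fifth its radius with $W(A) \neq W(B_i)$, let $B_{i+1}$ be such a cap, and otherwise stop. Then $B_i$ has radius $5^{D-i}r$ and $\dim W(B_i) \leq D-i$. A cap $B_D$ would meet $Y$ and yet have $W(B_D)=0$, which is impossible. So the process stops at a cap $B_* \subseteq B$ of some radius $\rho \geq 5r$. By construction, $W(A) = W(B_*) \neq 0$ for every cap $A \subseteq B_*$ of radius $\rho/5$.

Let $T$ be the union of the sets $T_y$ with $y \in Y \cap B_*$. Equivalently, $T$ is the nonempty set of coordinates that do not vanish identically on $W(B_*)$. It suffices to show that $T$ meets $B_*$.

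Suppose it does not, and let $z \in T$ and $B' \subseteq B_*$ be given by Lemma~\ref{lem:onesided}. Since $W(B') = W(B_*)$, the coordinate $z$ does not vanish on $W(B')$. Hence $z \in T_y$ for some $y \in Y \cap B'$. But then the whole shell around $y$ through $z$ lies in $T_y \subseteq T$, contrary to the lemma.
\end{proof}

\subsection{Prime divisors of the size}

Let
\[
R = 2 \cdot 5^{n(n+3)/2},
\]
and let $M$ be the largest number of points in a shell of $C$ of radius at most $R\eta$.

\begin{theorem}\label{thm:primes}
Let $n \geq 3$ and let $C \subseteq S^{n-1}$ be balanced. Then every prime $p$ with
\[
\max\{M,n\} < p \leq \frac{1}{2\eta}
\]
divides $|C|$.
\end{theorem}

\begin{proof}
Suppose $p$ is such a prime and does not divide $N = |C|$. By Lemma~\ref{lem:design}, the set $C$ is a $(2p-2)$-design. By Lemma~\ref{lem:integral},
\begin{equation}\label{eq:short}
\langle x,y\rangle \in \Oo \qquad \text{for all } x,y \in C \text{ with } d(x,y) \leq R\eta.
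\end{equation}
Let
\[
Y = \{y \in C \mid \langle x,y\rangle \notin \Oo \text{ for some } x \in C\},
\]
and put $D = n(n+1)/2$ and $r = 5^D\eta$, so that $5^n r = R\eta/2$.

We first show that some cap of radius $r$ is disjoint from $Y$. If not, apply Proposition~\ref{prop:local} to the set $Y$, the polynomial $q(u)=u$, and any cap of radius $5^n r$. The Gram matrix has rank at most $n$ and no zero column. We obtain $x \in C$ and $y \in Y$ with $d(x,y) \leq R\eta$ and
\[
|\langle x,y\rangle|_p = \max_{x' \in C} |\langle x',y\rangle|_p > 1,
\]
which contradicts \eqref{eq:short}. So there is a cap $B$ of radius $r$ with $B \cap Y = \emptyset$.

Next we find two suitable points in $B$. Let $q(u) = 1-u^2$. The matrix $(q(\langle x,y\rangle))_{x,y \in C}$ has rank at most $D$, because each column is the restriction to $C$ of the quadratic form $x \mapsto \langle x,x\rangle - \langle x,y\rangle^2$. Since $C$ is a $2$-design, we have
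\[
\sum_{x \in C} q(\langle x,y\rangle) = \frac{N(n-1)}{n} \qquad \text{for all } y \in C.
\]
The right-hand side is a $p$-adic unit, so every column has an entry with $|\cdot|_p \geq 1$. The set $C$ meets every cap of radius $\eta$, and $B$ has radius $5^D\eta$. Proposition~\ref{prop:local}, now applied to the set $C$ itself, gives $x,y \in C \cap B$ whose inner product $\tau = \langle x,y\rangle$ satisfies $|1-\tau^2|_p \geq 1$. Since $x, y \notin Y$, we conclude that
\begin{equation}\label{eq:frame}
|1-\tau^2|_p = 1 \qquad\text{and}\qquad \langle z,x\rangle, \langle z,y\rangle \in \Oo \quad\text{for all } z \in C.
\end{equation}

In particular $\tau \neq \pm 1$, and the vectors $y$ and $(x-\tau y)/\sqrt{1-\tau^2}$ are orthonormal. The moments of the sphere are given by
\[
\int z_1^{2i} z_2^{2j} \, d\sigma(z) = \frac{(2i-1)!!\,(2j-1)!!}{n(n+2)\cdots(n+2i+2j-2)};
\]
see, e.g., \cite{Folland}. The prime $p$ is odd, so we may take $2i=2j=p-1$. The design property then gives
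\[
\sum_{z \in C} \langle z,y\rangle^{p-1} \bigl(\langle z,x\rangle - \tau\langle z,y\rangle\bigr)^{p-1}
= \frac{(1-\tau^2)^{(p-1)/2}\, N\, ((p-2)!!)^2}{n(n+2)\cdots(n+2p-4)}.
\]
By \eqref{eq:frame}, the left-hand side lies in $\Oo$ and the numerator on the right is a unit of $\Oo$. The $p$ integers $n-2, n, n+2, \ldots, n+2p-4$ represent all residue classes modulo $p$. Since $0 < n-2 < p$, the first of them is not divisible by $p$, so the denominator is. Hence the right-hand side does not lie in $\Oo$, a contradiction.
\end{proof}

The last step fails for $n=2$, as it must in view of the regular polygons.

\section{Bounds for balanced configurations}\label{sec:bounds}

The product of the primes up to $X$ is at most $4^X$ for all $X \geq 1$, and it is at least $2^X$ for $X \geq 41$ \cite{RS}. Let $C$ be balanced. If $1/(2\eta) \geq 41$, then Theorem~\ref{thm:primes} gives $2^{1/(2\eta)} \leq 4^{\max\{M,n\}}N$. In all cases we therefore have
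\begin{equation}\label{eq:main}
\frac{1}{2\eta} \leq \max\bigl\{41,\; 2\max\{M,n\} + \log_2 N\bigr\}.
\end{equation}
We use this inequality in two ways. The first gives an explicit bound for codes to which no point can be added at a distance larger than the minimal angle.

\begin{theorem}\label{thm:saturated}
Let $n \geq 3$. If $C \subseteq S^{n-1}$ is balanced and $\eta \leq \theta$, then $|C| \leq 5^{n^4}$.
\end{theorem}

\begin{proof}
By \eqref{eq:volume}, we have $M \leq (1+2R)^{n-1} \leq M_0$, where
\[
M_0 = 5^{(n-1)(n+1)(n+2)/2}.
\]
Put $w = N^{1/(n-1)}$. By \eqref{eq:volume} and \eqref{eq:main},
\[
w \leq \frac{2\pi}{\theta} \leq \frac{2\pi}{\eta} \leq 4\pi(2M_0 + \log_2 N) \leq 8\pi M_0 + 8\pi n\sqrt{w},
\]
where we used $\log_2 w \leq 2\sqrt{w}$. If $w > 125M_0$, then $8\pi M_0 < w/2$, so $w < (16\pi n)^2 < 125M_0$, which is absurd. Hence $w \leq 125M_0$ and
\[
\log_5 N \leq 3(n-1) + \tfrac12 (n^2-1)(n^2+n-2) \leq \tfrac13 n^4 + \tfrac23 n^4. \qedhere
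\]
\end{proof}

The second use needs no assumption on the covering radius.

\begin{theorem}\label{thm:sparse}
For each $n \geq 3$ there is a constant $c_n$ such that every balanced configuration in $S^{n-1}$ with minimal angle $\theta$ has at most
\[
c_n\, \theta^{-(n-1)+1/(n-1)}
\]
points.
\end{theorem}

\begin{proof}
Let $\delta = N\theta^{n-1}$. We have $\delta \ll 1$ by \eqref{eq:volume} and $\eta \ll \theta/\delta$ by Lemma~\ref{lem:holes}. A shell of radius at most $R\eta$ lies on a Euclidean sphere of dimension $n-2$ and radius at most $R\eta$, and its points are at Euclidean distance at least $2\theta/\pi$ from each other. Thus
\[
M \ll (1+\eta/\theta)^{n-2} \ll \delta^{-(n-2)}.
\]
Moreover, $\log_2 N \ll \theta^{-1/2}$ by \eqref{eq:volume}. Now \eqref{eq:main} gives
\[
\frac{\delta}{\theta} \ll \frac{1}{\eta} \ll \delta^{-(n-2)} + \theta^{-1/2}.
\]
So $\delta^{n-1} \ll \theta$ or $\delta \ll \theta^{1/2}$. Since $n \geq 3$ and $\theta \leq \pi$, in both cases $\delta \ll \theta^{1/(n-1)}$.
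\end{proof}

We do not expect this exponent to be sharp. For $m = \lfloor n/2 \rfloor$, consider the points $(\zeta_1,\ldots,\zeta_m)/\sqrt{m}$ of $\mathbb{C}^m \subseteq \R^n$, where the $\zeta_i$ range over the $k$th roots of unity and $k \geq 3$. This configuration is balanced, because it is homogeneous and the symmetries that permute and conjugate the coordinates fix only the line through $(1,\ldots,1)$ in $\mathbb{C}^m$. It has on the order of $\theta^{-\lfloor n/2 \rfloor}$ points. We do not know whether a balanced configuration can be substantially larger.

\section{Applications to spherical codes}\label{sec:applications}

\subsection{Finiteness of universal optima}

In this section, we show that universal optima satisfy the hypotheses of Theorem~\ref{thm:saturated}. For $x \in C$, let $v(x,u)$ be the component orthogonal to $x$ of the sum of the shell $S(x,u)$. Then $v(x,\pm 1) = 0$, and $C$ is balanced exactly when all the vectors $v(x,u)$ vanish.

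\begin{lemma}\label{lem:minimizers}
Let $g \colon [-1,1) \to [0,\infty)$ be continuously differentiable with $g' > 0$. If $C$ minimizes the energy for $f = g^k$ for an unbounded set of exponents $k \geq 1$, then $C$ is balanced and $\eta \leq \theta$.
\end{lemma}

\begin{proof}
For each such $k$ and each $x \in C$, the gradient of the energy with respect to $x$ vanishes, so
\[
\sum_{-1<u<1} g(u)^{k-1} g'(u)\, v(x,u) = 0.
\]
If some $v(x,u)$ were nonzero, then the term with the largest such $u$ would dominate the others for large $k$. Hence $C$ is balanced.

Suppose $\eta > \theta$. Choose $z \in S^{n-1}$ at distance $\eta$ from $C$, and choose $x \in C$ with a neighbor at distance $\theta$. Replacing $x$ by $z$ changes the energy by at most
\[
2(N-1)\,g(\cos\eta)^k - 2\,g(\cos\theta)^k.
\]
This is negative for large $k$, which contradicts minimality.
\end{proof}

The Riesz $s$-energy of $C$ is the sum of $\|x-y\|^{-s}$ over the pairs of distinct points, where $\|\cdot\|$ is the Euclidean norm.

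\begin{theorem}\label{thm:universal}
Let $n \geq 3$. Up to isometry, there are finitely many universally optimal configurations in $S^{n-1}$, and each has at most $5^{n^4}$ points. The same holds for the configurations that minimize the energy for $f(u) = (1+u)^k$ for infinitely many integers $k \geq 1$, and for those that minimize the Riesz $s$-energy for an unbounded set of exponents $s>0$.
\end{theorem}

\begin{proof}
A universal optimum minimizes the energy for $(1+u)^k$ for all integers $k \geq 1$. So in each case Lemma~\ref{lem:minimizers} applies, with $g(u) = 1+u$ or $g(u) = (2-2u)^{-1/2}$. Theorem~\ref{thm:saturated} bounds the size, and Lemma~\ref{lem:finite} gives finiteness.
\end{proof}

A finite set of lines through the origin of $\R^n$ is universally optimal in $\R\mathbb{P}^{n-1}$ if it minimizes the sum of $f(\langle x,y\rangle^2)$ over pairs of distinct lines, for every smooth $f$ on $[0,1)$ whose derivatives are all nonnegative \cite{CK}. Here $x$ and $y$ are unit vectors spanning the lines.

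\begin{theorem}
For $n \geq 3$, there are finitely many universally optimal configurations in $\R\mathbb{P}^{n-1}$ up to isometry.
\end{theorem}

\begin{proof}
Take such a configuration with at least two lines, and let $C = -C$ be the set of unit vectors on them. Then $v(x,-u) = -v(x,u)$, and in particular $v(x,0)=0$. Stationarity for $f(u) = u^k$ gives
\[
\sum_{0<u<1} u^{2k-1} v(x,u) = 0 \qquad \text{for all } k \geq 1,
\]
so $C$ is balanced. Suppose $\eta > \theta$. Since $C$ is antipodal, we have $\eta \leq \pi/2$. Take a line that makes angle $\theta$ with another one, and replace it by the line through a point at distance $\eta$ from $C$. This changes the energy by at most $2N\cos^{2k}\eta - 2\cos^{2k}\theta$, which is negative for large $k$. Hence $\eta \leq \theta$, and we conclude by Theorem~\ref{thm:saturated} and Lemma~\ref{lem:finite}.
\end{proof}

Our argument does not cover the complex and quaternionic projective spaces, for which we have no analogue of Lemma~\ref{lem:integral}.

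\subsection{Optimal codes and Riesz ground states}

Theorem~\ref{thm:sparse} also applies to configurations that solve a single optimization problem. Recall that $C$ is an optimal spherical code if no set of the same size has a larger minimal angle.

\begin{theorem}
For each $n \geq 3$, only finitely many optimal spherical codes in $S^{n-1}$ are balanced, up to isometry.
\end{theorem}

\begin{proof}
A greedy construction shows that an optimal code of size $N$ has $\theta^{-1} \ll N^{1/(n-1)}$. If the code is balanced, then Theorem~\ref{thm:sparse} gives $N \ll N^{1-1/(n-1)^2}$. So $N$ is bounded, and Lemma~\ref{lem:finite} applies.
\end{proof}

For the last application, we use that minimizers of the Riesz $s$-energy are well separated. For fixed $s > n-3$, they satisfy
\begin{equation}\label{eq:separation}
\theta \geq c\,(N\log N)^{-1/(n-1)}
\end{equation}
with $c>0$ depending on $n$ and $s$. This is due to Kuijlaars and Saff \cite{KS} for $s \geq n-1$, and to Dragnev and Saff \cite{DS} for $n-3<s<n-1$. The range includes the harmonic energy $s=n-2$, which was the subject of the search in \cite{Ballinger}.

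\begin{theorem}
Let $n \geq 3$ and $s > n-3$. For all sufficiently large $N$, no $N$-point minimizer of the Riesz $s$-energy on $S^{n-1}$ is balanced. Moreover, such a minimizer is a critical point of the Riesz $s'$-energy for fewer than $N$ exponents $s' > 0$.
\end{theorem}

\begin{proof}
For a balanced minimizer, Theorem~\ref{thm:sparse} and \eqref{eq:separation} bound $N$ by a constant times $(N\log N)^{1-1/(n-1)^2}$, which fails for large $N$.

So for large $N$, a minimizer has $v(x,u_0) \neq 0$ for some $x$ and $u_0$. If it is a critical point for the exponent $s'$, then
\[
\sum_{-1<u<1} (2-2u)^{-s'/2-1}\, \langle v(x,u), v(x,u_0)\rangle = 0.
\]
As a function of $s'$, the left-hand side is a nontrivial linear combination of at most $N-1$ distinct real exponentials. It therefore has at most $N-2$ real zeros.
\end{proof}

\end{document}
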